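\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\rk}{\mathsf{rk}}
\newcommand{\Dam}{\widetilde{D}}

\title{Optimal XOR Lemmas for Rectangle Covers\\ and Amortized Deterministic Communication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove two lower bounds for the $n$-fold xor $f^{\oplus n}$ of a total Boolean function $f$. Both hold for every $n$ and every $f$ that is not of the form $\alpha(x)\oplus\beta(y)$. The first determines the cover number $C$ by monochromatic rectangles: $\log C(f^{\oplus n})=\Theta(n\log C(f))$. This strengthens the xor lemma of Iyer and Rao, and in particular removes its additive loss. The second is $D(f^{\oplus n})\geq n\cdot\Dam(f)/5$, where $D$ is deterministic communication complexity and $\Dam(f)$ is the amortized cost of computing all the answers to many instances of $f$. No bound linear in $n$ can exceed this one by more than a factor of $5$, for any $f$. Moreover, once $n\geq 2^{D(f)}$, computing the xor of $n$ answers costs as much as computing all $n$ of them, up to an absolute constant factor.
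\end{abstract}

\section{Introduction}

Is it cheaper to compute the parity of $n$ answers than to compute the answers themselves? We study this question for deterministic two-party protocols and for rectangle covers. Background on both can be found in \cite{KN}.

Let $f:\calX\times\calY\to\{0,1\}$, where $\calX,\calY$ are finite. For $x\in\calX^n$ and $y\in\calY^n$, set
\begin{align*}
f^n(x,y)&=(f(x_1,y_1),\dotsc,f(x_n,y_n)),\\
f^{\oplus n}(x,y)&=f(x_1,y_1)\oplus\dotsb\oplus f(x_n,y_n).
\end{align*}
We use $D(f)$ for the deterministic communication complexity of $f$, $C(f)$ for the size of the smallest cover of $\calX\times\calY$ by rectangles on which $f$ is constant, and $\rk(f)$ for the real rank of the matrix $(-1)^{f(x,y)}$. Both $\log C(f)$ and $\log\rk(f)$ are at most $D(f)$.

Say that $f$ \emph{splits} on a rectangle if it can be written there as $\alpha(x)\oplus\beta(y)$. The functions that split on their whole domain are exactly those with $\rk(f)=1$. For them $D(f^{\oplus n})\leq2$ for all $n$, so an xor lemma can only concern functions with $\rk(f)\geq2$.

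Feder, Kushilevitz, Naor and Nisan \cite{FKNN} proved that computing $f^n$ takes $\Omega(\sqrt{D(f)})-O(\log\log(|\calX||\calY|))$ bits per copy. Iyer and Rao obtained a bound for the xor.

\begin{theorem}[\cite{IR}]\label{thm:IR}
$D(f^{\oplus n})\geq\log C(f^{\oplus n})\geq n\cdot\Big(\frac{\Omega(D(f))}{\log\rk(f)}-\log\rk(f)\Big)$.
\end{theorem}

This is vacuous when $D(f)\ll\log^2\rk(f)$. Yang observed that for $D(f^{\oplus n})$ this range can be handled by the multiplicativity of rank; see Iyer \cite{Iyer}, who also extends Theorem~\ref{thm:IR} to outer functions other than parity. For $D(f)$ above an absolute constant, the two arguments together give
\begin{equation}\label{eq:previous}
D(f^{\oplus n})\geq n\cdot\Omega\Big(\frac{D(f)}{\log\rk(f)}+\log\rk(f)\Big).
\end{equation}
The rank argument gives nothing for covers. In the other direction, Mackenzie and Saffidine \cite{MS} constructed total functions for which solving many copies together saves a constant fraction of the communication.

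There is also a line of xor lemmas for randomized communication and information complexity \cite{BBCR,Yu,IRmarginal,SY}. Recently Sherstov \cite{Sherstov} proved an optimal one for information complexity, valid for all total functions with $\rk(f)\geq2$. These arguments produce randomized protocols, and do not bound covers or deterministic communication from above.

Our first result determines the middle term of Theorem~\ref{thm:IR} up to a constant factor.

\begin{theorem}\label{thm:cover}
If $\rk(f)\geq2$, then for every $n\geq1$,
\[\frac n{16}\cdot\log C(f)\leq\log C(f^{\oplus n})\leq n\cdot\log C(f).\]
\end{theorem}

For $\rk(f)\geq2$, Lov\'asz and Saks \cite{LS} proved $D(f)=O(\log C(f)\cdot\log\rk(f))$, and Aho, Ullman and Yannakakis \cite{AUY} proved $D(f)=O(\log^2C(f))$. Substituting these bounds removes the subtracted terms from Theorem~\ref{thm:IR} and from the bound of \cite{FKNN}.

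\begin{corollary}\label{cor}
If $\rk(f)\geq2$, then
$D(f^{\oplus n})\geq\log C(f^{\oplus n})\geq n\cdot\Omega\Big(\frac{D(f)}{\log\rk(f)}+\sqrt{D(f)}\Big)$.
\end{corollary}

Theorem~\ref{thm:cover} can be quadratically stronger, per copy, than \eqref{eq:previous}. Pabbaraju \cite[Corollary 4.1]{Pabbaraju} gives functions on $O(m^2)$ bits whose $1$-inputs can be partitioned into $2^{O(m)}$ rectangles, but whose $0$-inputs need $2^{\Omega(m^2)}$ rectangles to cover. Append a $2^m\times2^m$ identity matrix as a second diagonal block, so that $\log\rk(f)=\Theta(m)$ and $D(f)=\Theta(m^2)$. Then \eqref{eq:previous} gives $\Omega(nm)$, while Theorem~\ref{thm:cover} gives the tight bound $\Omega(nm^2)$.

Our second result identifies the best possible coefficient of $n$ in a lower bound on $D(f^{\oplus n})$. The \emph{amortized communication complexity} \cite{FKNN} is
\[\Dam(f)=\lim_{m\to\infty}D(f^m)/m,\]
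where the limit exists by sub-additivity. Since $D(f^{\oplus n})\leq D(f^n)$, any inequality $D(f^{\oplus n})\geq n\cdot Q(f)$ that holds for all $n$ must have $Q(f)\leq\Dam(f)$. We match this limit up to a constant.

\begin{theorem}\label{thm:amortized}
For every $f$ and every $n\geq1$, we have $D(f^{\oplus n})\geq n\cdot(\Dam(f)-2)/3$. If $\rk(f)\geq2$, then
\[D(f^{\oplus n})\geq n\cdot\Dam(f)/5.\]
\end{theorem}

Thus the xor problem and the direct sum problem are equivalent, function by function. For $\rk(f)\geq 2$ and any quantity $Q(f)$, the bound $D(f^{\oplus n})=\Omega(nQ(f))$ holds for all $n$ if and only if $D(f^n)=\Omega(nQ(f))$ does. We can also compare the two problems at the same value of $n$.

\begin{theorem}\label{thm:finite}
If $\rk(f)\geq2$ and $n\geq2$, then
\[D(f^{\oplus n})\leq D(f^n)\leq O\Big(1+\frac{D(f)}{\log n}\Big)\cdot D(f^{\oplus n}).\]
In particular, $D(f^{\oplus n})=\Theta(D(f^n))$ whenever $n\geq2^{D(f)}$.
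\end{theorem}

We have not been able to decide whether $D(f^{\oplus n})=\Theta(D(f^n))$ also holds for all smaller $n$.

To prove Theorem~\ref{thm:IR}, Iyer and Rao turn a large monochromatic rectangle of $f^{\oplus n}$ into one of $f$. Their argument relies on the two players' inputs being independent, whereas the cover number is governed by distributions in which the inputs may be correlated. The main step towards Theorem~\ref{thm:cover} is a version of their statement for arbitrary distributions. Here $\mu^n$ is the law of $n$ independent pairs $(x_i,y_i)$ drawn from $\mu$.

\begin{theorem}\label{thm:rectangle}
Let $\mu$ be any distribution on $\calX\times\calY$. If $f^{\oplus n}$ has a monochromatic rectangle of $\mu^n$-measure at least $2^{-k}$, then $f$ splits on a rectangle of $\mu$-measure at least $2^{-2k/n}$, and has a monochromatic rectangle of $\mu$-measure at least $2^{-2k/n-2}$.
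\end{theorem}

The coefficient $2$ of $k/n$ cannot be lowered. Let $f$ be equality on $q$ symbols, let $\mu$ be uniform on the diagonal, and let $n$ be even. For $U=\{x:x_1=x_2,\ x_3=x_4,\dotsc\}$, the function $f^{\oplus n}$ vanishes on $U\times U$, which has measure $q^{-n/2}$. On the other hand, every monochromatic rectangle of $f$ has measure at most $1/q$.

Our proofs start from the device, used in \cite{BBCR,IR}, of fixing Alice's inputs before coordinate $i$ and Bob's inputs after it. Instead of choosing one such fixing, we merge all of them by taking connected components, as in the common information of G\'acs and K\"orner \cite{GK}. This gives a grid in each coordinate, and $f$ splits on every cell of the grid. For Theorem~\ref{thm:rectangle} we show that some cell has large measure. For Theorems~\ref{thm:amortized} and~\ref{thm:finite} we show that the players can cheaply name the cells containing all $n$ of their inputs.

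\section{Preliminaries and Notation}

Logarithms are to base $2$. Given a tuple $x$, its prefix before coordinate $i$ is $x_{<i}$ and its suffix after coordinate $i$ is $x_{>i}$. For a permutation $\sigma$ of $[n]$, let $x^\sigma=(x_{\sigma(1)},\dotsc,x_{\sigma(n)})$. The output of a protocol is determined by its transcript. Implicit constants are absolute, except in $O_f(\cdot)$, where they may depend on $f$.

For $a,a'\in\calX$ and $b,b'\in\calY$, let
\[\Delta(a,a';b,b')=f(a,b)\oplus f(a,b')\oplus f(a',b)\oplus f(a',b').\]

\begin{proposition}\label{prop:split}
The function $f$ splits on a nonempty rectangle $A\times B$ if and only if $\Delta(a,a';b,b')=0$ for all $a,a'\in A$ and $b,b'\in B$. In that case $A\times B$ is a union of at most four monochromatic rectangles.
\end{proposition}
\begin{proof}
If $f=\alpha\oplus\beta$, the terms of $\Delta$ cancel in pairs. Conversely, fix $(a',b')\in A\times B$ and take $\alpha(a)=f(a,b')$ and $\beta(b)=f(a',b)\oplus f(a',b')$. The four rectangles are given by the values of $\alpha$ and $\beta$.
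\end{proof}

We write $H$ for Shannon entropy. We use the chain rule, sub-additivity, and the inequality $H(Z|W)\leq H(Z|W')$ when $W'$ is a function of $W$. These facts and the next three are standard; see \cite{CT}.

\begin{proposition}[Gibbs' inequality]\label{prop:gibbs}
Let $\mu$ be a distribution on a finite set, and let $Z$ be a random variable that always satisfies $Z\in S$ and $\mu(Z)>0$. Then $H(Z)\leq\E[\log(1/\mu(Z))]+\log\mu(S)$.
\end{proposition}

\begin{proposition}[Shannon code]\label{prop:code}
Given finitely many positive weights $w_j$ of sum at most $1$, there is a prefix-free code in which $j$ has a codeword of length $\lceil\log(1/w_j)\rceil$.
\end{proposition}

For $x\in\calX^n$, the \emph{empirical distribution} $\nu_x$ is the distribution of $x_i$ for a uniformly random $i\in[n]$. Let $P(x)$ be the probability that $n$ independent samples from $\nu_x$ form a rearrangement of $x$. We use the same notation for $y\in\calY^n$.

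\begin{proposition}\label{prop:types}
$P(x)\geq(n+1)^{-|\calX|}$, and $P(x)\geq e^{-n}$.
\end{proposition}

The first bound is \cite[Theorem 11.1.4]{CT}. The second holds because $n$ independent uniform indices in $[n]$ are distinct with probability $n!/n^n\geq e^{-n}$.

Finally, the sign matrix of $f^{\oplus n}$ is the $n$th tensor power of the sign matrix of $f$. Hence
\begin{equation}\label{eq:linear}
D(f^{\oplus n})\geq n\log\rk(f)\geq n\qquad\text{if }\rk(f)\geq2.
\end{equation}

\section{Proof of Theorem~\ref{thm:rectangle}}\label{sec:rectangle}

Let $U\times V\subseteq\calX^n\times\calY^n$ be a nonempty monochromatic rectangle of $f^{\oplus n}$, and let $i\in[n]$. Form a graph on $\{x_i:x\in U\}$ by joining $x_i$ to $x'_i$ whenever $x,x'\in U$ and $x_{<i}=x'_{<i}$. Call its connected components the \emph{row classes} of coordinate $i$, and write $A_i(a)$ for the class containing $a$. Likewise, form a graph on $\{y_i:y\in V\}$ by joining $y_i$ to $y'_i$ whenever $y,y'\in V$ and $y_{>i}=y'_{>i}$. Its components are the \emph{column classes}, written $B_i(b)$. By construction, for $x\in U$ and $y\in V$,
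\begin{equation}\label{eq:determined}
A_i(x_i)\text{ is determined by }x_{<i},\qquad\text{and}\qquad B_i(y_i)\text{ is determined by }y_{>i}.
\end{equation}

\begin{lemma}\label{lem:grid}
If $A$ is a row class and $B$ is a column class of the same coordinate $i$, then $f$ splits on $A\times B$.
\end{lemma}
\begin{proof}
Take $x,x'\in U$ with $x_{<i}=x'_{<i}$, and $y,y'\in V$ with $y_{>i}=y'_{>i}$. Since $f^{\oplus n}$ is constant on $\{x,x'\}\times\{y,y'\}$,
\[0=f^{\oplus n}(x,y)\oplus f^{\oplus n}(x,y')\oplus f^{\oplus n}(x',y)\oplus f^{\oplus n}(x',y')=\bigoplus_{j=1}^n\Delta(x_j,x'_j;y_j,y'_j).\]
The terms with $j<i$ vanish because $x_j=x'_j$, and those with $j>i$ vanish because $y_j=y'_j$. So $\Delta(a,a';b,b')=0$ whenever $a,a'$ are adjacent and $b,b'$ are adjacent. Now
\[\Delta(a,a'';b,b')=\Delta(a,a';b,b')\oplus\Delta(a',a'';b,b'),\]
and the same identity holds in the second pair of arguments. Summing along a path in $A$, and then along a path in $B$, gives $\Delta(a,a';b,b')=0$ for all $a,a'\in A$ and $b,b'\in B$. Proposition~\ref{prop:split} finishes the proof.
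\end{proof}

By decreasing $k$, we may assume that $\mu^n(U\times V)=2^{-k}$. Let $\rho$ be the largest $\mu$-measure of a rectangle on which $f$ splits. Sample $(X,Y)$ from $\mu^n$ conditioned on $U\times V$, and put
\[Z_i=(X_i,Y_i),\qquad K_i=A_i(X_i),\qquad L_i=B_i(Y_i),\qquad c_i=\E\Big[\log\frac1{\mu(Z_i)}\Big].\]
Each possible value $z$ of $Z=(Z_1,\dotsc,Z_n)$ has probability $2^k\prod_i\mu(z_i)$, so $H(Z)=\sum_ic_i-k$.

We always have $Z_i\in K_i\times L_i$, and Lemma~\ref{lem:grid} gives $\mu(K_i\times L_i)\leq\rho$. Apply Proposition~\ref{prop:gibbs} first to $Z_i$ with $S=\calX\times\calY$, and then to $Z_i$ conditioned on each value of $(K_i,L_i)$. After averaging, we get
\begin{equation}\label{eq:gibbs}
H(Z_i)\leq c_i,\qquad H(Z_i|K_iL_i)\leq c_i+\log\rho.
\end{equation}
Now expand $H(Z)$ by the chain rule once in each direction:
\begin{align*}
2H(Z)&=\sum_{i=1}^n\big(H(Z_i|Z_{<i})+H(Z_i|Z_{>i})\big)\\
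&\leq\sum_{i=1}^n\big(H(Z_i|K_i)+H(Z_i|L_i)\big)\tag{by \eqref{eq:determined}}\\
&=\sum_{i=1}^n\big(2H(Z_i)-H(K_i)-H(L_i)\big)\tag{$Z_i$ determines $K_i,L_i$}\\
&\leq\sum_{i=1}^n\big(2H(Z_i)-H(K_iL_i)\big)\tag{sub-additivity}\\
&=\sum_{i=1}^n\big(H(Z_i)+H(Z_i|K_iL_i)\big)\\
&\leq2\sum_{i=1}^nc_i+n\log\rho.\tag{by \eqref{eq:gibbs}}
\end{align*}
Therefore $-2k\leq n\log\rho$, that is, $\rho\geq2^{-2k/n}$. By Proposition~\ref{prop:split}, $f$ has a monochromatic rectangle of measure at least $\rho/4$.

\section{Proof of Theorem~\ref{thm:cover}}

The $n$-fold products of the rectangles in a cover for $f$ form a cover for $f^{\oplus n}$. This proves the upper bound.

For the lower bound, let $C^*(f)$ be the least number such that, for every distribution $\mu$ on $\calX\times\calY$, some monochromatic rectangle of $f$ has $\mu$-measure at least $1/C^*(f)$. This is the fractional cover number studied in \cite{KKN}. By averaging, $1\leq C^*(f)\leq C(f)$. The greedy algorithm gives a converse inequality that loses a factor of the input length \cite{Lovasz,KKN}. For total functions, a fooling set argument bounds that factor by $C^*(f)$ itself. (A bound with no dependence on input length was obtained in a related setting, zero-error public-coin protocols, in \cite{DHPTU}.)

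\begin{lemma}\label{lem:fractional}
The matrix of $f$ has at most $2^{C^*(f)}$ distinct rows and at most $2^{C^*(f)}$ distinct columns. Moreover, $C(f)\leq4\,C^*(f)^2$.
\end{lemma}
\begin{proof}
Write $c=C^*(f)$. Let $S_1\subseteq\calX$ contain one representative of each distinct row, and assume $|S_1|\geq2$, since otherwise the bound on rows is trivial. As long as $|S_j|\geq2$, choose a column $b_j$ that is not constant on $S_j$. It divides $S_j$ into two nonempty parts. Let $S_{j+1}$ be a part of size at least $|S_j|/2$, and choose $a_j$ in the other part. The process stops after $r\geq\log|S_1|$ steps.

For $j<j'$ we have $a_{j'}\in S_{j+1}$, and so $f(a_j,b_j)\neq f(a_{j'},b_j)$. Hence no monochromatic rectangle contains two of the $r$ pairs $(a_j,b_j)$. The uniform distribution on these pairs shows that $r\leq c$, so $|S_1|\leq2^c$. The argument for columns is the same.

It suffices to cover a submatrix that has one copy of each row and column, and such a submatrix has at most $4^c$ entries. Apply the definition of $c$ repeatedly to the uniform distribution on the entries not yet covered. Each rectangle found covers at least a $1/c$ fraction of them. After $\lceil2c^2\rceil\leq4c^2$ steps, at most $4^ce^{-2c}<1$ entries remain.
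\end{proof}

Set $t=\frac1n\log C(f^{\oplus n})$. For every $\mu$, some rectangle in an optimal cover for $f^{\oplus n}$ has $\mu^n$-measure at least $2^{-tn}$. So Theorem~\ref{thm:rectangle} gives $\log C^*(f)\leq2t+2$, and Lemma~\ref{lem:fractional} gives
\[\log C(f)\leq4t+6.\]

Since $\rk(f)\geq2$, Proposition~\ref{prop:split} provides a $2\times2$ rectangle on which $f$ does not split. Let $\mu$ be uniform on its four entries. A rectangle on which $f$ splits must miss one of its rows or one of its columns, and so has $\mu$-measure at most $1/2$. Theorem~\ref{thm:rectangle} now gives $2^{-2t}\leq1/2$. Thus $t\geq1/2$, and $\log C(f)\leq4t+6\leq16t$, as required.

\section{Proof of Theorem~\ref{thm:amortized}}\label{sec:amortized}

Deleting repeated rows and columns of $f$ changes none of the quantities in Theorems~\ref{thm:amortized} and~\ref{thm:finite}, so we assume that there are none. Put
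\[d=D(f^{\oplus n}),\qquad\ell=\lceil\log\max\{|\calX|,|\calY|\}\rceil,\qquad g=n\ell+2.\]
Fix a protocol $\pi$ for $f^{\oplus n}$ of cost $d$. By a \emph{leaf} we mean one of the at most $2^d$ nonempty monochromatic rectangles into which $\pi$ partitions the inputs. Each leaf has its own row and column classes, defined as in Section~\ref{sec:rectangle}.

To compute $f^n$, the players will run $\pi$ and then announce the classes of their inputs in every coordinate. By Lemma~\ref{lem:grid}, two more bits per coordinate then reveal all the answers. The next lemma shows that few inputs lie in classes that are expensive to announce.

\begin{lemma}\label{lem:kraft}
For every leaf $U\times V$ and every distribution $\nu$ on $\calX$,
\[\sum_{x\in U:\ \nu^n(x)>0}\ \prod_{i=1}^n\frac{\nu(x_i)}{\nu(A_i(x_i))}\leq1.\]
The same holds for $V$ and the column classes, with any distribution on $\calY$.
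\end{lemma}
\begin{proof}
Generate a random string $z$ one coordinate at a time. Given $z_{<i}$, abort if no element of $U$ begins with it. Otherwise, by \eqref{eq:determined}, all elements of $U$ that begin with $z_{<i}$ have their $i$th coordinate in one row class $A$. Abort if $\nu(A)=0$, and otherwise draw $z_i$ from $\nu$ conditioned on $A$. The term of $x$ in the sum is exactly the probability that this process outputs $x$. For $V$, generate the coordinates in the reverse order.
\end{proof}

A deterministic protocol must handle the exceptional inputs too. The players avoid them by permuting the coordinates before running $\pi$. As in Newman's theorem \cite{Newman}, a short list of permutations suffices. Each player can tell alone which permutations are unsuitable for their own input, so they can agree on one without randomness.

\begin{lemma}\label{lem:permute}
There is a deterministic protocol of cost at most $d+2\lceil\log g\rceil$ with the following property. On every input $(x,y)\in\calX^n\times\calY^n$, its transcript determines a permutation $\sigma$ and a leaf containing $(x^\sigma,y^\sigma)$, and the classes $K_i=A_i(x^\sigma_i)$ and $L_i=B_i(y^\sigma_i)$ of that leaf satisfy
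\begin{equation}\label{eq:weights}
\sum_{i=1}^n\log\frac1{\nu_x(K_i)}\leq d+\log\frac{2g^2}{P(x)},\qquad
\sum_{i=1}^n\log\frac1{\nu_y(L_i)}\leq d+\log\frac{2g^2}{P(y)}.
\end{equation}
\end{lemma}
\begin{proof}
Let $\eps=1/(2g^2)$. Call $x\in\calX^n$ \emph{bad} if there is a leaf $U\times V$ with $x\in U$ and
\[\prod_{i=1}^n\nu_x(A_i(x_i))<\eps\cdot2^{-d}\cdot P(x).\]
Define bad strings $y\in\calY^n$ in the same way, using column classes.

Let $\mathcal O$ be the set of rearrangements of a fixed string in $\calX^n$. All strings in $\mathcal O$ share the same empirical distribution $\nu$ and the same value of $P$, and each has $\nu^n$-measure $P/|\mathcal O|$. A string of $\mathcal O$ that is bad on account of a given leaf therefore contributes more than $2^d/(\eps|\mathcal O|)$ to that leaf's sum in Lemma~\ref{lem:kraft}. So each leaf accounts for at most $\eps2^{-d}|\mathcal O|$ bad strings, and at most an $\eps$ fraction of $\mathcal O$ is bad. It follows that for every $x$, the string $x^\sigma$ is bad with probability at most $\eps$ when $\sigma$ is uniformly random. The same is true for every $y$.

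Fill a $g\times g$ table with independent uniformly random permutations. For a fixed $x$, the probability that $x^\sigma$ is bad for at least $g$ entries $\sigma$ of the table is at most
\[\binom{g^2}{g}\eps^g\leq(g^2\eps)^g=2^{-g},\]
and likewise for a fixed $y$. Since $|\calX|^n+|\calY|^n\leq2^{g-1}$, we can fix a table in which every $x$ and every $y$ is made bad by fewer than $g$ entries.

Alice names a row of the table in which no entry makes $x$ bad. Bob names an entry $\sigma$ of that row that does not make $y$ bad. They then run $\pi$ on $(x^\sigma,y^\sigma)$. Neither string is bad, and permuting a string changes neither its empirical distribution nor $P$. This gives \eqref{eq:weights}.
\end{proof}

Here is the protocol for $f^n$.
\begin{enumerate}
\item The players run the protocol of Lemma~\ref{lem:permute}.
\item Alice sends $\nu_x$ and Bob sends $\nu_y$. This takes $(|\calX|+|\calY|)\lceil\log(n+1)\rceil$ bits.
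\item Alice sends the tuple $(K_1,\dotsc,K_n)$, using Proposition~\ref{prop:code} with the weights $\prod_i\nu_x(K_i)$. The row classes of each coordinate are disjoint, so the weights of all tuples sum to at most $1$. Bob sends $(L_1,\dotsc,L_n)$ in the same way.
\item By Lemma~\ref{lem:grid}, $f=\alpha_i\oplus\beta_i$ on $K_i\times L_i$, for functions $\alpha_i,\beta_i$ fixed in advance for this rectangle. For each $i$, Alice sends $\alpha_i(x^\sigma_i)$ and Bob sends $\beta_i(y^\sigma_i)$.
\end{enumerate}
The transcript determines $\sigma$ and every $f(x^\sigma_i,y^\sigma_i)$, and hence $f^n(x,y)$. By \eqref{eq:weights} and the first bound in Proposition~\ref{prop:types}, each of the two messages in step 3 has length at most $d+O_f(\log(n+1))$. So for every $n$,
\begin{equation}\label{eq:simulation}
D(f^n)\leq3D(f^{\oplus n})+2n+O_f(\log(n+1)).
\end{equation}

Running $\pi$ on $m$ blocks of $n$ coordinates shows that $D(f^{\oplus mn})\leq mD(f^{\oplus n})$. Apply \eqref{eq:simulation} with $mn$ in place of $n$, divide by $mn$, and let $m\to\infty$. The result is
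\[\Dam(f)\leq\frac{3D(f^{\oplus n})}n+2,\]
which is the first claim. If $\rk(f)\geq2$, then by \eqref{eq:linear} the right-hand side is at most $5D(f^{\oplus n})/n$.

\section{Proof of Theorem~\ref{thm:finite}}

The first inequality is immediate. For the second, we keep the notation of Section~\ref{sec:amortized}. Sending the empirical distributions may now be too expensive, so we replace them by small samples.

Suppose first that $C^*(f)>n^{1/3}$. Then Theorem~\ref{thm:cover} gives $d\geq\frac n{16}\log C(f)\geq\frac{n\log n}{48}$, and so
\[D(f^n)\leq nD(f)\leq48\cdot\frac{D(f)}{\log n}\cdot d.\]

We may therefore assume that $C^*(f)\leq n^{1/3}$. Since $f$ has no repeated rows or columns, Lemma~\ref{lem:fractional} gives $\ell\leq\lceil n^{1/3}\rceil$, and hence $\log g=O(\log n)$. Recall from \eqref{eq:linear} that $d\geq n$. The players run the protocol of Lemma~\ref{lem:permute}, at cost $O(d)$. By the second bound in Proposition~\ref{prop:types}, both sums in \eqref{eq:weights} are at most
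\[W=d+n\log e+\log(2g^2)=O(d).\]

Let $p_i=\nu_x(K_i)$, and call $i$ \emph{heavy for Alice} if $p_i\geq n^{-1/2}$. Since $\sum_i\log(1/p_i)\leq W$ and every term is nonnegative, at most $2W/\log n$ coordinates are not heavy for her.

Consider a list of $s=\lceil8\sqrt n\ln(2n)\rceil$ independent samples from $\nu_x$, with empirical distribution $\hat\nu$. For each heavy $i$, the Chernoff bound gives
\[\Pr[\hat\nu(K_i)<p_i/2]\leq e^{-sp_i/8}\leq\frac1{2n}.\]
So there is a list in $\calX^s$ with $\hat\nu(K_i)\geq p_i/2$ for all heavy $i$. Alice sends the first such list, using $s\ell=O(n^{5/6}\log n)=O(n)$ bits. She sends the set of her heavy coordinates using $n$ more bits. For each heavy $i$, she then sends $K_i$, using Proposition~\ref{prop:code} with the weights that $\hat\nu$ gives to the row classes of coordinate $i$. This codeword has length at most $\log(1/p_i)+2$. In total she sends $W+O(n)=O(d)$ bits. Bob does the same with $\nu_y$ and the classes $L_i$.

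If a coordinate is heavy for both players, then $K_i\times L_i$ is now known to both, and two bits determine the value of $f$ there by Lemma~\ref{lem:grid}. At most $4W/\log n$ coordinates remain. Both players know which they are, and they run an optimal protocol for $f$ on each one. Altogether,
\[D(f^n)\leq O(d)+2n+\frac{4W}{\log n}\cdot D(f)=O\Big(1+\frac{D(f)}{\log n}\Big)\cdot d.\]

\end{document}
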